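\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\gh}{\langle c\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}

\title{Pre-Calabi-Yau structures and Lagrangian thickenings}
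\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the space of pre-Calabi-Yau structures on an arbitrary dg category over a field of characteristic zero is weakly equivalent to the space of its formal Lagrangian thickenings. The proof rests on a noncommutative Lagrangian neighbourhood theorem. It follows that every relative Calabi-Yau structure, in the sense of C. Brav and T. Dyckerhoff, induces a canonical pre-Calabi-Yau structure on its target, with no restriction on the degrees. The construction is functorial: gluing a Calabi-Yau cobordism, or localizing, gives a functor that strictly preserves all the double brackets.
\end{abstract}

\section{Introduction}

Pre-Calabi-Yau structures are due to M. Kontsevich and Y. Vlassopoulos (see \cite{KTV1}), and were found independently in \cite{TZ} and \cite{Se}. Such a structure on a dg category $A$ is a family of operations with several inputs and outputs that solves a Maurer-Cartan equation. It plays the role of a Poisson structure. Indeed, N. Iyudu, Kontsevich and Vlassopoulos \cite{IKV} identified the double Poisson brackets of \cite{VdB1} with pre-Calabi-Yau structures of a particular shape. D. Fern\'andez and E. Herscovich \cite{FH} extended this to dg and homotopy brackets, and began the study of functoriality (see also \cite{LV}). A pre-Calabi-Yau structure makes the Hochschild complex of $A$ into a partial two-dimensional field theory (see \cite{KTV1}, Thm.~1). It is however hard to construct one, because infinitely many equations have to be solved.

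There is a second way to generalize Calabi-Yau categories to spaces with a boundary. A \emph{relative (left) Calabi-Yau structure} on a dg functor $C\to A$ is a single nondegenerate class in relative negative cyclic homology (see \cite{BD}). These classes can be glued, and they are known to exist for manifolds with boundary, anticanonical divisors, topological Fukaya categories and microlocal sheaves (see \cite{BD} and \cite{KL}). They play the role of Lagrangian morphisms.

In commutative derived geometry the source of a Lagrangian morphism is Poisson (see \cite{MS}). K. Costello and N. Rozenblyum proposed that a Poisson structure is the same thing as a Lagrangian morphism to a formal thickening (see \cite{Sp}, \cite{Ca}, and \cite{To} for the case of derived schemes). One is led to ask whether the two noncommutative notions are related in the same way.

Some cases are known. When $C$ is empty, smooth Calabi-Yau structures correspond to nondegenerate pre-Calabi-Yau structures (see \cite{Ye1}, \cite{Pr} and \cite{KTV2}). In finite dimension, Lagrangian subalgebras of proper Calabi-Yau algebras give pre-Calabi-Yau structures (see \cite{KTV1}). The closest work to ours is that of J. P. Pridham \cite{Pr}. For connective algebras, and prestacks on them, with perfect cotangent complex, he compares bi-Lagrangian structures with nondegenerate double co-isotropic structures. He deduces double Poisson structures on moduli functors attached to relative Calabi-Yau categories. His co-isotropic structures involve a map to an algebra of polyvector fields twisted by a Poisson structure, as does our Theorem \ref{thm:darboux}. For connective smooth algebras, the passage from Lagrangian to Poisson structures should therefore be credited to him. Categories of coherent sheaves and Fukaya categories, which motivated the theory, are in general not connective.

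Our first main result, Theorem \ref{thm:equiv}, answers the question for every dg category $A$. \emph{The space of pre-Calabi-Yau structures of dimension $n$ on $A$ is weakly equivalent to the classifying space of the Lagrangian thickenings of $A$ of dimension $n$.} A Lagrangian thickening is a complete curved dg category with quotient $A$, together with a nondegenerate relative negative cyclic cycle. We do not assume that $A$ is smooth, proper or connective.

Our second main result, Theorem \ref{thm:relative}, applies this to dg functors. \emph{Every relative Calabi-Yau structure on $C\to A$ induces a pre-Calabi-Yau structure on $A$, unique up to a contractible choice, and the latter determines the formal completion of $C$ along $A$.} All the examples listed above thus acquire pre-Calabi-Yau structures, and the associated field theories, by one construction.

Our third main result, Theorem \ref{thm:functorial}, concerns morphisms. \emph{If $A$ is obtained from $A^{\circ}$ by gluing a Calabi-Yau cobordism to its boundary, or by a localization, then the induced structures can be chosen so that $A^{\circ}\to A$ commutes strictly with all the brackets.} For double Poisson algebras these are the morphisms studied in \cite{FH}, Subsection 5.2.

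The method is a formal version of the neighbourhood theorem of A. Weinstein \cite{We}, and it is related to the Darboux theorems of \cite{VdB2} and \cite{JS}. We solve simultaneously for the pre-Calabi-Yau structure, for a chart, and for a homotopy between two cycles, and we show that the linearization of this system is acyclic. The thickenings are formal objects, and we do not claim that each of them comes from a functor between smooth dg categories.

Section \ref{sec:notation} sets up a differential calculus on series of words, which takes care of all the signs. Section \ref{sec:thick} defines Lagrangian thickenings, and Section \ref{sec:precy} attaches one to each pre-Calabi-Yau structure. Section \ref{sec:core} proves the neighbourhood theorem and the equivalence. Section \ref{sec:relative} treats relative Calabi-Yau structures, their functoriality and some applications.

\section{Notations and conventions}\label{sec:notation}

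\subsection{Generalities}

We fix a field $\kk$ of characteristic zero and an integer $n$. Gradings are cohomological, commutators are graded, and the Koszul rule is in force. Maps that commute with the differentials up to a sign depending only on the degree are also called chain maps.

A small dg category is \emph{semi-free} if it is the path category of a graded quiver whose arrows can be well ordered so that the differential of each one involves only earlier arrows. Every dg category has a semi-free resolution. Throughout, $A$ is semi-free, with set of arrows $\cX$ and differential $\partial$. A dg subcategory is \emph{cellular} if it is generated by a subquiver.

We write $A^{e}=A\otimes A^{\mathrm{op}}$ and $A^{!}=\mathbf{R}\Hom_{A^{e}}(A,A^{e})$. The category $A$ is \emph{smooth} if it is perfect over $A^{e}$. In this case, for a semi-free bimodule $L$, a cocycle of degree $j$ in $L\otimes_{A^{e}}A$ defines a morphism $A^{!}[-j]\to L$ in the derived category.

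\subsection{Words and series}

Let $\cY$ be a second set of graded arrows between the objects of $A$, which is declared to be either \emph{discrete} or \emph{compact}. We also place a loop $c_{a}$ of degree $1$, the \emph{ghost}, at each object $a$, and we usually omit its index. For each arrow $z$ of these three kinds, let $\delta z$ be a parallel arrow of degree $|z|+1$. A \emph{word} is a path in all these letters.

The \emph{weight} of a word is the number of occurrences in it of elements of $\cY$, with or without $\delta$. Its \emph{type} is its weight if $\cY$ is discrete, and the sequence of these elements if $\cY$ is compact. A \emph{series} is a homogeneous formal linear combination of parallel words that involves finitely many words of each type. \emph{Cyclic series} are defined in the same way from closed words modulo signed rotation. We write $F^{m}$ for the part of weight at least $m$, and $\gr^{m}$ for the part of weight $m$.

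Let $B$ be the graded category of series in $\cX\cup\cY$, and let $B\gh$ be the one in which ghosts are also allowed. Then $B/F^{1}B=A$. If $\cY$ is discrete, $B$ is an ordinary completed tensor category over $A$.

All functors and derivations between such categories will be \emph{continuous}. This means that they are given by substitution, that their values on $\cY$ lie in $F^{1}$ and that, if $\cY$ is compact, each type occurs in only finitely many of these values. Each type in the target then receives contributions from finitely many types in the source, so series are sent to series. A map has \emph{weight $k$} if it raises the weight by exactly $k$.

\subsection{Cartan calculus}

We extend $\delta$ to a derivation of degree $1$ and square zero, and we extend functors to all words so that they commute with $\delta$. For a derivation $\xi$ of $B\gh$, let $\iota_{\xi}$ be the derivation with $\iota_{\xi}z=0$ and $\iota_{\xi}\delta z=\xi(z)$, and put $L_{\xi}=[\iota_{\xi},\delta]$. Evaluation on letters gives
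\[
[L_{\xi},\delta]=0,\qquad [\iota_{\xi},\iota_{\zeta}]=0,\qquad [L_{\xi},\iota_{\zeta}]=\iota_{[\xi,\zeta]},\qquad [L_{\xi},L_{\zeta}]=L_{[\xi,\zeta]}.
\]
The same definitions apply to derivations along a functor. Two derivations will be used repeatedly. The \emph{Euler derivation} $E$ multiplies a word by its weight. The derivation $e$, of degree $-1$, sends $c_{a}$ to $1_{a}$ and kills $\cX\cup\cY$.

\subsection{Coefficients}\label{sub:coeff}

If $V$ is a complex of series, or of continuous maps, and $I$ is a complex of vector spaces, then $V(I)$ denotes the same construction with coefficients in $I$. It is functorial in $I$, and preserves homotopies and finite limits. If $H(I)$ is finite dimensional, $V(I)$ is thus homotopy equivalent to $V\otimes H(I)$. Hence the quasi-isomorphisms below remain so with coefficients in such an $I$.

When the coefficients form a commutative dg algebra $\Lambda$, all maps are $\Lambda$-linear, and the differential of $\Lambda$ is tacitly added to every differential. We denote by $\Omega_{q}$ the algebra of polynomial forms on the simplex $\Delta^{q}$.

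\section{Lagrangian thickenings of dg categories}\label{sec:thick}

\subsection{Curved derivations and curved functors}

A word is \emph{basic} if ghosts occur in it only under $\delta$. A derivation is \emph{basic} if its values on all letters are basic. A \emph{curved derivation} is a derivation $Q$ of $B\gh$ of degree $1$ of the form
\[
Qz=dz-[c,z]\quad (z\in\cX\cup\cY),\qquad Qc=h-c^{2},
\]
where $dz\in B$, $h\in F^{1}B$, and $dx\equiv\partial x$ modulo $F^{1}$ for $x\in\cX$. For $\cY=\emptyset$ there is only one, which we denote by $Q_{A}$. A \emph{curved functor} $\varphi:B\gh\to B'\gh$ is a functor of degree $0$ that is the identity on objects and modulo $F^{1}$, sends $B$ to $B'$, and satisfies $\varphi(c)=c+\alpha$ with $\alpha\in F^{1}B'$. One computes
\begin{equation}\label{eq:curved}
\begin{aligned}
Q^{2}z&=d^{2}z-[h,z], & (Q'\varphi-\varphi Q)z&=d'\varphi z+[\alpha,\varphi z]-\varphi dz,\\
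Q^{2}c&=dh, & (Q'\varphi-\varphi Q)c&=h'+d'\alpha+\alpha^{2}-\varphi h.
\end{aligned}
\end{equation}
Thus $Q^{2}$ and $Q'\varphi-\varphi Q$ are always basic. They vanish exactly when $(B,d,h)$ is a curved dg category and $(\varphi,\alpha)$ is a morphism of such.

We write $Q_{0}$ and $\varphi_{0}$ for the components of weight zero. If $\xi$ is a basic derivation along $\varphi_{0}$, then $[Q_{0},\xi]$ is basic as well. Indeed, the terms of $Q_{0}$ containing ghosts contribute $(-1)^{|\xi|}[\xi(c),\varphi_{0}z]$ to its value on $z\in\cX\cup\cY$, and nothing to its value on $c$.

Suppose that $Q^{2}=0$. Then $M=\gr^{1}B$ is a dg bimodule over $A$. If $\cY$ is discrete, it is free on $\cY$ as a graded bimodule. If $\cY$ is compact, then $M=\Hom_{A^{e}}(N,A^{e})$, where $N$ is free on a basis dual to $\cY$. By continuity, the differential of $M$ is then the transpose of a differential on $N$. More generally, in the compact case,
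\begin{equation}\label{eq:grm}
\gr^{m}B=\Hom_{\Gamma}\big(N^{\otimes m},A^{\otimes(m+1)}\big),\qquad \Gamma=(A^{e})^{\otimes m},
\end{equation}
where the copies of $A^{e}$ act between consecutive tensor factors.

\begin{definition}
A \emph{thickening} of $A$ is a pair $(B,Q)$ with $Q^{2}=0$ such that $M$ (in the discrete case) or $N$ (in the compact case) is a semi-free bimodule.
\end{definition}

The compact case is needed because, for $A$ not smooth, the dual of the diagonal bimodule has to be taken with its linear topology.

\subsection{The negative cyclic complex}

Let $\Cyc(B)$ be the space of basic cyclic series without $\delta$, and let $X(B)$ be the space of basic cyclic series with exactly one $\delta$. A subscript $m$ denotes the part of weight $m$. Put $\kappa=\delta\iota_{e}:X(B)\to X(B)$. This operator sends $\delta c\,w$ to $\delta w$, and kills the words without $\delta c$.

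\begin{lemma}
We have $\kappa^{2}=0$. If $Q$ is a curved derivation, $\varphi$ a curved functor and $\xi$ a basic derivation, possibly along $\varphi$, then $L_{Q}$, $\varphi$ and $L_{\xi}$ preserve $X$ and commute with $\kappa$ in the graded sense.
\end{lemma}

\begin{proof}
The operator $L_{e}$ kills basic words, so $\kappa^{2}=\delta L_{e}\iota_{e}=0$. The derivation $[c,-]$ vanishes on cyclic words, and $L_{Q}+[c,-]$ acts by
\begin{equation}\label{eq:LQ}
z\mapsto dz,\qquad \delta z\mapsto-\delta dz+[\delta c,z],\qquad \delta c\mapsto-\delta h
\end{equation}
for $z\in\cX\cup\cY$. Hence $L_{Q}$ preserves $X$, and this is clear for $\varphi$ and $L_{\xi}$. Finally $Q$, $\varphi$ and $\xi$ commute with $e$, as one sees on letters. So $L_{Q}$, $\varphi$ and $L_{\xi}$ commute with both $\iota_{e}$ and $\delta$.
\end{proof}

Let $u$ have degree $2$, and put $D=L_{Q}+u\kappa$ on $X(B)[[u]]$. Then $D^{2}=L_{Q^{2}}$. We also put $D_{0}=L_{Q_{0}}+u\kappa$.

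For $B=A$ this is a familiar complex. Let $K$ be the free $A$-bimodule on the letters $\delta x$ and $\delta c_{a}$, with the differential \eqref{eq:LQ}. The augmentation $\delta c_{a}\mapsto1_{a}$ makes $K[2]$ the standard short semi-free resolution of the diagonal, and $X(A)=K\otimes_{A^{e}}A$. Up to this shift, $(X(A),L_{Q_{A}},\kappa)$ is the $X$-complex of \cite{CQ}. It is a natural quotient of the Hochschild mixed complex, and the projection is a quasi-isomorphism because $K[2]$ is a resolution. Thus
\begin{equation}\label{eq:HC}
HC^{-}_{j}(A)=H^{2-j}\big(X(A)[[u]]\big).
\end{equation}
For a thickening $B$, the kernel $F^{1}X(B)[[u]]$ of the map to $X(A)[[u]]$ is the completed relative negative cyclic complex of $B\to A$. Classes of dimension $n$ have degree $3-n$ in it.

\subsection{Lagrangian structures}

The \emph{leading term} of $\eta\in F^{1}X(B)[[u]]$ is the element $\ell(\eta)\in\Cyc_{1}(B)$ obtained by applying $\iota_{E}$ to the reduction of $\eta$ modulo $u$ and $F^{2}$. Since $[Q_{0},E]=0$, the map $\ell$ is a chain map. Note that $\Cyc_{1}(B)$ equals $M\otimes_{A^{e}}A$ in the discrete case and $\Hom_{A^{e}}(N,A)$ in the compact case.

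\begin{definition}\label{def:lag}
A \emph{Lagrangian thickening} of $A$ of dimension $n$ is a thickening $B$ with a cocycle $\eta\in F^{1}X(B)[[u]]$ of degree $3-n$ such that
\begin{enumerate}
\item[\textup{(i)}] in the discrete case, $A$ is smooth and $\ell(\eta)$ defines an isomorphism $A^{!}[n-2]\to M$ in the derived category;
\item[\textup{(ii)}] in the compact case, $\ell(\eta):N\to A[2-n]$ is a quasi-isomorphism.
\end{enumerate}
A \emph{morphism} $(B,\eta)\to(B',\eta')$ is a pair $(\varphi,\gamma)$, formed by a curved functor and an element $\gamma\in F^{1}X(B')[[u]]$ of degree $2-n$, such that $Q'\varphi=\varphi Q$ and $\varphi\eta-\eta'=D'\gamma$.
\end{definition}

Morphisms compose by the rule $(\varphi',\gamma')(\varphi,\gamma)=(\varphi'\varphi,\varphi'\gamma+\gamma')$. Taking as $q$-simplices the morphisms with coefficients in $\Omega_{q}$, we obtain a simplicial category $\cL(A)$. To make it small, we bound the size of $\cY$ by a fixed infinite cardinal larger than the size of $A$. We will see that all its morphisms are filtered quasi-isomorphisms. Its classifying space $|\cL(A)|$ is therefore the moduli space of Lagrangian thickenings.

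\section{Pre-Calabi-Yau structures and cotangent categories}\label{sec:precy}

\subsection{The cotangent category}\label{sub:cot}

For each letter $z$ of $A\gh$, ghosts included, take an opposite arrow $z^{*}$ of degree $3-n-|z|$. Let $\Pi$ be the category of series for the compact set $\cY=\{z^{*}\}$. Consider the cyclic series
\[
t=\sum_{a}c_{a}^{*},\qquad \lambda=\sum_{z}z^{*}\delta z,\qquad \omega=\delta\lambda .
\]
We have $\iota_{e}\omega=\delta t$ and $\iota_{\xi}\omega=\sum_{z}\big(\xi(z^{*})\delta z\pm\xi(z)\delta z^{*}\big)$. The continuity of $\xi$ says precisely that this sum is a series. So $\xi\mapsto\iota_{\xi}\omega$ is a bijection from the basic derivations of weight $k\geq0$ onto $X_{k+1}(\Pi)$. Moreover, $\xi(t)=\iota_{\xi}\iota_{e}\omega=\iota_{e}\iota_{\xi}\omega$, which gives
\begin{equation}\label{eq:Ldt}
L_{\xi}\delta t=(-1)^{|\xi|}\kappa\,\iota_{\xi}\omega .
\end{equation}

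We now lift $Q_{A}$ to $\Pi\gh$. First extend it to a curved derivation $Q'$ by $Q'z^{*}=-[c,z^{*}]$. The element $L_{Q'}\lambda\in X_{1}(\Pi)$ contains no $\delta z^{*}$. It thus equals $-\sum v(z^{*})\delta z=-L_{v}\lambda$ for a unique basic derivation $v$ that kills $A\gh$. Put $Q_{0}=Q'+v$, so that $L_{Q_{0}}\lambda=0$. The derivation $Q_{0}^{2}$ kills $A\gh$ and preserves $\lambda$, hence it is zero. The equation $L_{Q_{0}}\lambda=0$ also says that the differential of $\gr^{1}\Pi$ is the transpose of that of $K$. So $(\Pi,Q_{0})$ is a compact thickening with $N=K[4-n]$. It is a complete form of the Calabi-Yau completion of \cite{Ke}.

\subsection{Pre-Calabi-Yau structures}

Let $\fn_{k}$ be the complex of basic derivations $p$ of $\Pi\gh$ of weight $k$ with $L_{p}\omega=0$, with differential $[Q_{0},-]$. Then $\fn=\prod_{k\geq1}\fn_{k}$ is a complete dg Lie algebra. The condition on $p$ means that $\iota_{p}\omega$ is $\delta$-closed. Since $L_{E}=[\iota_{E},\delta]$ is invertible in positive weight, we get isomorphisms
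\begin{equation}\label{eq:ham}
\fn_{k}\xrightarrow{\ p\mapsto\iota_{p}\omega\ }\delta\Cyc_{k+1}(\Pi)\xleftarrow{\ \delta\ }\Cyc_{k+1}(\Pi).
\end{equation}

\begin{definition}\label{def:precy}
A \emph{pre-Calabi-Yau structure} of dimension $n$ on $A$ is an element $\pi\in\fn$ of degree $1$ such that $Q_{\pi}=Q_{0}+\pi$ has square zero. The structures with coefficients in $\Omega_{q}$ are the $q$-simplices of a Kan complex $\cP(A)$.
\end{definition}

Let us recall why this is the usual notion. Under \eqref{eq:ham} the commutator becomes the necklace bracket, which contracts a letter $x^{*}$ of one word with a letter $x$ of the other. By \eqref{eq:grm}, $\Cyc_{m}(\Pi)$ is the complex of cyclic invariants of $\Hom_{\Gamma}(K[4-n]^{\otimes m},A^{\otimes m})$. Hence $\fn$ is the part with at least two outputs of the \emph{extended necklace Lie algebra} of W.-K. Yeung. By \cite{Ye1}, Section 2, the projection from the bar resolution to $K[2]$ embeds it as a dg Lie subalgebra of the cyclic higher Hochschild cochains of \cite{KTV1}. The embedding is a quasi-isomorphism in each weight, since both resolutions are semi-free. By \cite{DR}, $\cP(A)$ is then weakly equivalent to the space of pre-Calabi-Yau structures in the sense of \cite{KTV1} that extend the dg structure of $A$.

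Concretely, the coefficient of $z_{1}^{*},\dots,z_{m}^{*}$ in the invariant tensor attached to $\pi$ defines a bracket $\{\!\!\{z_{1},\dots,z_{m}\}\!\!\}\in A^{\otimes m}$. It extends to $A\gh$ as a derivation in each argument, and a ghost stands for a sector with no inputs. If the only nonzero brackets are those of two elements of $A$, we recover a double Poisson bracket of degree $n-2$, as in \cite{FH}, Thm.~5.2. The integer $d$ of that article is $2-n$.

For any $\pi\in\fn$ of degree $1$, the derivation $Q_{\pi}$ preserves $\omega$ and commutes with $e$, so it preserves $\delta t=\iota_{e}\omega$. As $\kappa\delta t=0$, the operator $D_{\pi}=L_{Q_{\pi}}+u\kappa$ satisfies
\begin{equation}\label{eq:dt}
D_{\pi}\delta t=0 .
\end{equation}
In the same way, $L_{p}\delta t=0$ for all $p\in\fn$. The leading term $\ell(\delta t)=t$ is the augmentation of $K$. We have proved the following statement.

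\begin{proposition}
If $\pi$ is a pre-Calabi-Yau structure, then $\Pi_{\pi}=(\Pi,Q_{\pi})$, with the cocycle $\delta t$, is a Lagrangian thickening of $A$.
\end{proposition}

\section{Pre-Calabi-Yau structures and Lagrangian thickenings}\label{sec:core}

\subsection{Two quasi-isomorphisms}

In this subsection all differentials are induced by $Q_{0}$, and $m\geq1$. Let $H_{m}(B)$ be the complex defined like $\Cyc_{m}(B)$, but with one of the $m$ letters from $\cY$ marked in each word. Moving the mark to the next such letter is an automorphism $\tau$ with $\tau^{m}=1$.

\begin{lemma}\label{lem:cyclic}
For every thickening $B$, the map $\delta:\Cyc_{m}(B)\to X_{m}(B)[[u]]$ is a quasi-isomorphism. So is its left inverse $\ell$ when $m=1$.
\end{lemma}

\begin{proof}
Write $X_{m}=X^{x}\oplus X^{c}\oplus X^{y}$, according to the kind of letter that carries $\delta$. By \eqref{eq:LQ}, $X^{c}$ and $X^{x}\oplus X^{c}$ are subcomplexes. Let $b:X^{x}\to X^{c}$ be the component $\delta x\mapsto[\delta c,x]$ of the differential.

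The letters from $\cY$ cut a cyclic word into $m$ gaps, and $b$ acts inside the gap that contains $\delta$. There it is the first map of the exact sequence $0\to\Omega^{1}A\to A\otimes A\to A\to0$, with the tensor product taken over the objects. Hence $b$ is injective, and its cokernel consists of the cyclic series with a marked gap. The subcomplex $J=X^{x}\oplus bX^{x}$ is acyclic and killed by $\kappa$, so we may replace $X_{m}$ by $X_{m}/J$.

Identify a gap with the letter that follows it. Then both $X^{y}$ and $X^{c}/bX^{x}$ are shifts of $H=H_{m}(B)$. The component $\delta y\mapsto[\delta c,y]$ becomes $1-\tau$, and $\kappa$ becomes $\nu=1+\tau+\dots+\tau^{m-1}$. So $(X_{m}/J)[[u]]$ is the product total complex of
\[
H\xrightarrow{1-\tau}H\xrightarrow{\ \nu\ }uH\xrightarrow{1-\tau}uH\xrightarrow{\ \nu\ }\cdots .
\]
The splitting $H=H^{\tau}\oplus(1-\tau)H$ decomposes this into the first copy of $H^{\tau}$ and a product of cones of isomorphisms. Finally, $\delta$ maps $\Cyc_{m}(B)$ isomorphically onto that copy.
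\end{proof}

Let $\Hom(M,\gr^{m}B')$ be the complex of continuous bimodule maps. An element $w=\sum_{y}y\,w_{y}$ of $\Cyc_{1}(B)$ defines an evaluation map
\[
\ev_{w}:\Hom(M,\gr^{m}B')\longrightarrow H_{m}(B'),\qquad \psi\mapsto\sum_{y}\psi(y)w_{y},
\]
where the first letter of weight one in $\psi(y)$ is marked. Cocycles $w$ give chain maps, and cohomologous cocycles give homotopic maps.

\begin{lemma}\label{lem:ev}
Let $(B,\eta)$ be a Lagrangian thickening, and let $B'$ be a compact thickening with bimodule $N'$. If $B$ is discrete, assume that $N'$ is perfect. Then $\ev_{\ell(\eta)}$ is a quasi-isomorphism. In particular, this always holds for $B'=\Pi$.
\end{lemma}

\begin{proof}
For a bimodule $L$ put $\Phi(L)=\Hom_{\Gamma}(N'^{\otimes m},L\otimes_{A^{e}}A^{\otimes(m+1)})$, where the tensor product uses the outer bimodule structure. We have $L\otimes_{A^{e}}A^{\otimes(m+1)}\cong L\otimes A^{\otimes(m-1)}$, and $N'^{\otimes m}$ is semi-free. So $\Phi$ preserves quasi-isomorphisms. Also $\Phi(A)=H_{m}(B')$.

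If $B$ is compact, continuity and \eqref{eq:grm} give $\Hom(M,\gr^{m}B')=\Phi(N)$. The evaluation is $\Phi$ applied to the quasi-isomorphism $\ell(\eta)$, and we are done.

If $B$ is discrete, lift $\ell(\eta)$ to a cocycle in $K[2]\otimes_{A^{e}}M$. The evaluation factors as
\[
\Hom(M,\gr^{m}B')\longrightarrow K[2]\otimes_{A^{e}}\gr^{m}B'\longrightarrow\Phi(K[2])\longrightarrow\Phi(A).
\]
The first map is a quasi-isomorphism, because the cocycle exhibits $M$ as a shift of the dual of the perfect bimodule $K$. The second is one, because $\Hom_{\Gamma}$ out of the perfect semi-free module $N'^{\otimes m}$ commutes with derived tensor products. The third is one by the first paragraph.
\end{proof}

\subsection{The neighbourhood theorem}

Let $(B,\eta)$ be a Lagrangian thickening. A \emph{chart} of it is a triple $(\pi,\varphi,\gamma)$, where $\pi$ is a pre-Calabi-Yau structure and $(\varphi,\gamma):(B,\eta)\to(\Pi_{\pi},\delta t)$ is a morphism. The charts with coefficients in $\Omega_{q}$ are the $q$-simplices of a simplicial set $\cS(B,\eta)$.

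\begin{theorem}\label{thm:darboux}
For every Lagrangian thickening, $\cS(B,\eta)$ is a nonempty contractible Kan complex, and the projection $\cS(B,\eta)\to\cP(A)$ is a Kan fibration.
\end{theorem}

\begin{proof}
We first show that every map $\partial\Delta^{q}\to\cS(B,\eta)$ extends to $\Delta^{q}$. Put $\Lambda=\Omega_{q}$, and let $I$ be the ideal of forms that vanish on the boundary, so that $I=\kk$ if $q=0$. Its cohomology has dimension one. We are given a chart with coefficients in $\Lambda/I$. Lift its coefficients in any way, to get an element $\pi\in\fn(\Lambda)$ of degree $1$, a curved functor $\varphi$ and an element $\gamma$. The errors
\[
R_{1}=-Q_{\pi}^{2},\qquad R_{2}=Q_{\pi}\varphi-\varphi Q,\qquad R_{3}=\varphi\eta-\delta t-D_{\pi}\gamma
\]
have coefficients in $I$. By \eqref{eq:curved}, $R_{1}$ lies in $\fn(I)$ and $R_{2}$ is a basic derivation along $\varphi$. From $Q^{2}=0$, $D\eta=0$ and \eqref{eq:dt} we obtain
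\begin{equation}\label{eq:bianchi}
[Q_{\pi},R_{1}]=0,\qquad Q_{\pi}R_{2}+R_{2}Q+R_{1}\varphi=0,\qquad -D_{\pi}R_{3}+L_{R_{2}}\eta+L_{R_{1}}\gamma=0 .
\end{equation}

Say that the triple has \emph{order $k$} if $R_{1}$ and $R_{2}$ have no components of weight less than $k$, and $R_{3}\in F^{k+1}$. Every triple has order $0$. We will pass from order $k$ to order $k+1$ by changing $\pi$ and $\varphi$ in weight $k$ and $\gamma$ in weight $k+1$, by terms with coefficients in $I$. These corrections converge to the required chart. Let $\eta_{1}$ and $\gamma_{1}$ be the components of weight one.

Assume first that $k=0$. The functor $\varphi_{0}$ is the identity on $A\gh$, so it amounts to a bimodule map $\psi:M\to\gr^{1}\Pi$. Since $\eta_{1}$ has weight one, $\varphi_{0}\eta_{1}$ depends linearly on $\psi$. It is the value at $\psi$ of the chain map
\[
\Hom(M,\gr^{1}\Pi)\longrightarrow X_{1}(\Pi)[[u]]
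\]
given by substitution in $\eta_{1}$. The composite of this map with $\ell$ is $\pm\ev_{\ell(\eta)}$. By Lemmas \ref{lem:cyclic} and \ref{lem:ev} its cone is acyclic, and it remains so with coefficients in $I$. Now $R_{1}$ has no component of weight zero. The lowest components of $R_{2}$ and $R_{3}$ are $[Q_{0},\psi]$ and $\varphi_{0}\eta_{1}-D_{0}\gamma_{1}-\delta t$, and they form a cocycle of the cone. Subtracting a primitive of it from $(\psi,\gamma_{1})$ gives a triple of order $1$.

Assume now that $k\geq1$. Then $\varphi_{0}$ commutes with $Q_{0}$, and
\begin{equation}\label{eq:orderone}
\varphi_{0}\eta_{1}=\delta t+D_{0}\gamma_{1}.
\end{equation}
Let $T^{j}$ be the space of triples $(p,\xi,\chi)$ with coefficients in $I$, where
\begin{itemize}
\item $p\in\fn_{k}$ has degree $j+1$;
\item $\xi:B\gh\to\Pi\gh$ is a basic derivation along $\varphi_{0}$ of weight $k$ and degree $j$;
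\item $\chi\in X_{k+1}(\Pi)[[u]]$ has degree $j+2-n$.
\end{itemize}
Define
\[
\mathbf{d}(p,\xi,\chi)=\big(-[Q_{0},p],\ [Q_{0},\xi]+p\varphi_{0},\ -D_{0}\chi+L_{\xi}\eta_{1}-(-1)^{j}L_{p}\gamma_{1}\big).
\]
The first two components of $\mathbf{d}^{2}$ vanish at once. The third is $L_{p}(\varphi_{0}\eta_{1}-D_{0}\gamma_{1})=L_{p}\delta t=0$. So $T$ is a complex.

The components of $R_{1}$, $R_{2}$ and $R_{3}$ of weights $k$, $k$ and $k+1$ form an element $r\in T^{1}$. The lowest components of \eqref{eq:bianchi} say that $\mathbf{d}r=0$. Given $(p,\xi,\chi)\in T^{0}$, add $p$ to $\pi$, add $\chi$ to $\gamma$, and add $\xi(z)$ to $\varphi(z)$ for each letter $z$. Since $k\geq1$, the terms that are not linear in the correction, or that involve the higher components of the data, have higher weight. So the new triple has order $k$, and $r$ is replaced by $r+\mathbf{d}(p,\xi,\chi)$. It only remains to prove the following.

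\begin{fact}\label{fact:acyclic}
The complex $T$ is acyclic.
\end{fact}

\begin{proof}
Let $T'$ be the complex defined in the same way from the data $B=\Pi$, $\varphi_{0}=\mathrm{id}$, $\eta_{1}=\delta t$ and $\gamma_{1}=0$. Consider the map
\[
(p,\xi,\chi)\mapsto\big(p,\ \iota_{\xi}\omega-(-1)^{j}u\chi\big).
\]
It is a bijection from $T'$ to the cone of the map $\fn_{k}\to X_{k+1}(\Pi)[[u]]$, $p\mapsto\iota_{p}\omega$, with coefficients in $I$. It is a chain map by \eqref{eq:Ldt} and the identity $L_{Q_{0}}\iota_{\xi}\omega=\iota_{[Q_{0},\xi]}\omega$. The cone is acyclic by \eqref{eq:ham} and Lemma \ref{lem:cyclic}. So $T'$ is acyclic.

By \eqref{eq:orderone}, the formula
\[
(p,\xi,\chi)\mapsto\big(p,\ \xi\varphi_{0},\ \chi+(-1)^{j}L_{\xi}\gamma_{1}\big)
\]
defines a chain map $T'\to T$. Filter both complexes by imposing successively the conditions $p=0$, $\xi|_{A\gh}=0$ and $\xi=0$. The map is the identity on three of the four graded pieces. On the remaining one it is the precomposition with $\psi$,
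\[
\psi^{*}:\Hom(\gr^{1}\Pi,\gr^{k+1}\Pi)(I)\longrightarrow\Hom(M,\gr^{k+1}\Pi)(I).
\]
Applying $\ell$ to \eqref{eq:orderone} shows that $\psi\ell(\eta)$ is cohomologous to $t$. Hence $\ev_{\ell(\eta)}\circ\psi^{*}$ is homotopic to $\ev_{t}$. Both evaluations are defined over $\kk$, so they are quasi-isomorphisms by Lemma \ref{lem:ev} and Subsection \ref{sub:coeff}. Therefore $\psi^{*}$ is a quasi-isomorphism, and so is $T'\to T$.
\end{proof}

This proves the first assertion. For the second, let $I$ be the ideal of forms that vanish on a horn, which is acyclic. Now $\pi$ is given over $\Lambda$, so $R_{1}=0$, and we may only use corrections with $p=0$. The cone used for $k=0$, and the subcomplex of $T$ where $p=0$, have finite filtrations whose quotients are of the form $V(I)$. They are thus acyclic, and the same induction applies.
\end{proof}

\begin{corollary}\label{cor:qis}
Every morphism of Lagrangian thickenings induces quasi-isomorphisms on all the $\gr^{m}$.
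\end{corollary}

\begin{proof}
The target has a chart. By the two-out-of-three property, we may therefore assume that the target is $(\Pi_{\pi},\delta t)$. Then $\psi\ell(\eta)$ is cohomologous to $t$.

In the compact case, $\psi$ is the transpose of a map $K[4-n]\to N$ that commutes up to homotopy with the quasi-isomorphisms to $A[2-n]$. This map is thus a homotopy equivalence, and we conclude by \eqref{eq:grm}. In the discrete case, $\psi$ is inverse to the isomorphism $A^{!}[n-2]\to M$. So $M^{\otimes m}$ is a semi-free model of the dual of the perfect $\Gamma$-module $K[4-n]^{\otimes m}$. We conclude by comparing $\gr^{m}B=M^{\otimes m}\otimes_{\Gamma}A^{\otimes(m+1)}$ with \eqref{eq:grm}.
\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:equiv}
Let $A$ be any semi-free dg category and let $n\in\mathbb{Z}$. There is a canonical zigzag of weak equivalences
\[
\cP(A)\simeq|\cL(A)| .
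\]
On connected components it is the bijection
\[
\bigg\{\begin{matrix}\text{pre-Calabi-Yau structures on $A$}\\ \text{of dimension $n$, up to gauge equivalence}\end{matrix}\bigg\}
\longrightarrow
\bigg\{\begin{matrix}\text{Lagrangian thickenings of $A$}\\ \text{of dimension $n$, up to equivalence}\end{matrix}\bigg\}
\]
that sends $\pi$ to $(\Pi_{\pi},\delta t)$.
\end{theorem}

\begin{proof}
Precomposition makes $\cS$ a contravariant simplicial functor on $\cL(A)$, and it commutes with the projections to $\cP(A)$. Let $W$ be the homotopy colimit of $\cS$, given by the bar construction. We have maps $|\cL(A)|\leftarrow W\to\cP(A)$.

The first one is a weak equivalence, because every $\cS(B,\eta)$ is contractible. For the second, recall that homotopy colimits commute with homotopy fibres over a fixed base. By Theorem \ref{thm:darboux}, the homotopy fibre of $\cS(B,\eta)\to\cP(A)$ over $\pi$ is its strict fibre. This is the mapping space from $(B,\eta)$ to $(\Pi_{\pi},\delta t)$. So the homotopy fibre of $W\to\cP(A)$ is the homotopy colimit of a representable functor, which is contractible. The last assertion follows by considering the chart $(\pi,\mathrm{id},0)$ of $(\Pi_{\pi},\delta t)$.
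\end{proof}

\begin{remark}
The proof applies to any full subcategory of $\cL(A)$ that contains all the $(\Pi_{\pi},\delta t)$. One may for instance keep only the compact thickenings. If $A$ has finitely many objects and arrows, then $\Pi$ is also discrete, and one may keep only the discrete ones.
\end{remark}

\section{Pre-Calabi-Yau structures and relative Calabi-Yau structures}\label{sec:relative}

\subsection{Relation between objects}

Let $C\to A$ be a dg functor with smooth target. A class in $HC^{-}_{n}(A,C)$ has an underlying relative Hochschild class, which defines a morphism of bimodules
\begin{equation}\label{eq:nondeg}
A^{!}[n]\longrightarrow\cone\big(A\Lot_{C}A\to A\big).
\end{equation}
We call the class \emph{nondegenerate} if \eqref{eq:nondeg} is invertible. This is one of the conditions in the definition of a relative left Calabi-Yau structure in \cite{BD}. We will need neither the other conditions nor the smoothness of $C$.

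Every dg functor is quasi-equivalent to the inclusion of a cellular subcategory in a semi-free category: resolve the source, and then attach objects and arrows. We call such an inclusion $C\subseteq A$ a \emph{presentation}, and we fix one. Let $K_{C}\subseteq K$ be the subbimodule generated by the $\delta z$ with $z$ a letter of $C\gh$. The target of \eqref{eq:nondeg} is $(K/K_{C})[2]$. By \eqref{eq:HC}, the class is represented by an element $\eta\in X(A)[[u]]$ of degree $2-n$ with $D_{0}\eta\in X(C)[[u]]$. The morphism \eqref{eq:nondeg} is defined by the image of $\eta$, taken modulo $u$, in $(K/K_{C})\otimes_{A^{e}}A$.

We construct the \emph{formal completion} $\widehat{C}$ of $C$ along $A$ as a relative form of the extended de Rham algebra of \cite{GS}. Its discrete set $\cY$ has one arrow $\bar z$, parallel to $z$ and of degree $|z|+1$, for each letter $z$ of $A\gh$ that is not in $C\gh$. For the letters of $C\gh$ we put $\bar z=0$. Define derivations by
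\[
\rho z=\bar z,\qquad\rho\bar z=0,\qquad Q_{0}z=Q_{A}z,\qquad Q_{0}\bar z=-\rho Q_{A}z .
\]
Since $Q_{A}$ preserves $C\gh$, they anticommute and have square zero. Their sum $Q=Q_{0}+\rho$ is given by
\[
Qx=\partial x+\bar x-[c,x],\quad Qc=\bar c-c^{2},\quad Q\bar x=-\rho\partial x+[\bar c,x]-[c,\bar x],\quad Q\bar c=-[c,\bar c].
\]
So $Q$ is a curved derivation, with curvature $\bar c$. The map $\iota_{\rho}:\delta z\mapsto\bar z$ identifies the semi-free bimodule $K/K_{C}$ with $\gr^{1}\widehat{C}$. Thus $\widehat{C}$ is a thickening, and the given functor factors as $C\subseteq\widehat{C}\to A$.

\begin{theorem}\label{thm:relative}
Let $\eta$ represent a nondegenerate class in $HC^{-}_{n}(A,C)$, for instance a relative Calabi-Yau structure, and put $\hat\eta=L_{\rho}\eta$.
\begin{enumerate}
\item[\textup{(i)}] The pair $(\widehat{C},\hat\eta)$ is a Lagrangian thickening. Hence there are a pre-Calabi-Yau structure $\pi$ of dimension $n$ on $A$ and a filtered quasi-isomorphism $(\widehat{C},\hat\eta)\to(\Pi_{\pi},\delta t)$, and the space of such data is contractible.
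\item[\textup{(ii)}] The gauge equivalence class of $\pi$ depends only on the class of $\eta$.
\item[\textup{(iii)}] Up to sign, the component of $\pi$ with two outputs represents the composite of $A\to\cone(A\Lot_{C}A\to A)$ with the inverse of \eqref{eq:nondeg}.
\end{enumerate}
\end{theorem}

\begin{proof}
On $X(\widehat{C})[[u]]$ we have $D=D_{0}+L_{\rho}$, where the two summands anticommute and have square zero. Moreover, $L_{\rho}$ kills $X(C)$. So $\hat\eta$ has weight one and degree $3-n$, and $D\hat\eta=-L_{\rho}D_{0}\eta=0$. From $[L_{\rho},\iota_{E}]=-\iota_{\rho}$ and $\iota_{E}\eta=0$ we see that $\ell(\hat\eta)$ is $-\iota_{\rho}\eta$ modulo $u$. Definition \ref{def:lag}, (i), is therefore the invertibility of \eqref{eq:nondeg}. The rest of (i) follows from Theorem \ref{thm:darboux} and Corollary \ref{cor:qis}.

Adding to $\eta$ an element of $X(C)[[u]]$ does not change $\hat\eta$. Adding $D_{0}\beta$ changes it by $-DL_{\rho}\beta$, which gives an isomorphic object of $\cL(A)$. This proves (ii).

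For (iii), let $(\pi,\varphi,\gamma)$ be a chart, and let $\pi_{1}$ and $\varphi_{1}$ be the components of weight one. The component of weight one of $Q_{\pi}\varphi=\varphi Q$, restricted to $A\gh$, reads
\[
\pi_{1}=\psi\rho-[Q_{0},\varphi_{1}].
\]
So $\pi_{1}$ and $\psi\rho$ define homotopic bimodule maps $K\to\gr^{1}\Pi$. The second is the projection $K\to K/K_{C}$ followed by $\psi$. By the proof of Corollary \ref{cor:qis}, $\psi$ is inverse to \eqref{eq:nondeg}, up to sign and shift.
\end{proof}

We say that $\pi$ is \emph{induced} by $\eta$. Since $\cS(\widehat{C},\hat\eta)\to\cP(A)$ is a fibration, the induced structures form exactly one gauge equivalence class. When $C$ is empty, we recover the known fact that a smooth Calabi-Yau structure gives a nondegenerate pre-Calabi-Yau structure.

\subsection{Relation between morphisms}

Let $A^{\circ}\subseteq A$ be a cellular subcategory. We call pre-Calabi-Yau structures $\pi^{\circ}$ on $A^{\circ}$ and $\pi$ on $A$ \emph{related} if the inclusion $A^{\circ}\gh\to A\gh$ commutes with all the brackets. In other words, the inclusion is a strict morphism of pre-Calabi-Yau categories.

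\begin{theorem}\label{thm:functorial}
Let $C^{\circ}\subseteq A^{\circ}\subseteq A$ be cellular subcategories, and let $\eta^{\circ}\in HC^{-}_{n}(A^{\circ},C^{\circ})$ be nondegenerate. In each of the following situations, $\eta^{\circ}$ and $\eta$ induce related pre-Calabi-Yau structures.
\begin{enumerate}
\item[\textup{(a)}] \textup{(Gluing.)} There are cellular subcategories $C\subseteq Z\subseteq A$ such that $A$ is generated by $A^{\circ}$ and $Z$, and $A^{\circ}\cap Z=C^{\circ}$. The class $\eta\in HC^{-}_{n}(A,C)$ is nondegenerate, and has the same image as $\eta^{\circ}$ in $HC^{-}_{n}(A,Z)$.
\item[\textup{(b)}] \textup{(Localization.)} The map $A\Lot_{A^{\circ}}A\to A$ is a quasi-isomorphism, $C=C^{\circ}$, and $\eta$ is the image of $\eta^{\circ}$.
\end{enumerate}
\end{theorem}

Situation (a) arises when a Calabi-Yau cospan $C^{\circ}\to Z\leftarrow C$ is glued to $C^{\circ}\to A^{\circ}$, as in \cite{BD}, Section 6. Situation (b) includes dg quotients and Morita equivalences.

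\begin{proof}
Call a letter of $A\gh$ \emph{old} if it belongs to $A^{\circ}\gh$, and \emph{new} otherwise. Suppose that each element of $\cY$ has been declared either old or \emph{null}, and give $\delta z$ the status of $z$. A word is null if it contains a null letter, and old if all its letters are old. A series is \emph{tame} if each of its words is old or null. A functor or derivation is tame if it sends old letters to tame series and null letters to null series. Such a map preserves both tame and null series. It can thus be \emph{restricted} to the old letters by discarding null words, and restriction is compatible with all our operations.

In $\Pi$, we declare $z^{*}$ old if $z$ is old, and null if $z$ is new. Then $\lambda$, $\omega$ and $\delta t$ are tame, and a basic derivation $\xi$ is tame if and only if $\iota_{\xi}\omega$ is. The construction of Subsection \ref{sub:cot} shows that $Q_{0}$ is tame, and that it restricts to the differential of the cotangent category $\Pi^{\circ}$ of $A^{\circ}$. The structures $\pi^{\circ}$ and $\pi$ are related exactly when $\pi$ is tame and restricts to $\pi^{\circ}$. Finally, let $\Pi'$ be the quotient of $\Pi$ by the null series. It is a compact thickening of $A$, with bimodule $K_{A^{\circ}}[4-n]$. This bimodule is perfect, because $A^{\circ}$ is smooth.

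We prove (a). Choose representatives such that $\eta-\eta^{\circ}\in X(Z)[[u]]$. In $\widehat{C}$, declare $\bar z$ null if $z$ belongs to $Z\gh$, and old otherwise. Since $Q_{A}$ preserves $A^{\circ}\gh$ and $Z\gh$, the derivation $Q$ is tame. The cocycle $\hat\eta=L_{\rho}\eta^{\circ}+L_{\rho}(\eta-\eta^{\circ})$ is tame too, its second summand being null. The restriction of $(\widehat{C},\hat\eta)$ is the Lagrangian thickening of $A^{\circ}$ defined by $\eta^{\circ}$. It is therefore enough to find a tame chart of $(\widehat{C},\hat\eta)$.

We run the proof of Theorem \ref{theorem:dummy} with $\Lambda=I=\kk$, using only tame triples. Their errors are tame, and the maps in the proof of Fact \ref{fact:acyclic} preserve the tame subcomplexes. So we only need the tame versions of Lemmas \ref{lem:cyclic} and \ref{lem:ev}, with target $\Pi$ and source $\widehat{C}$ or $\Pi$. Let $V$ be any of $\Cyc_{m}$, $X_{m}[[u]]$, $H_{m}$ and $\Hom(M,\gr^{m}-)$. There are exact sequences
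\[
0\to V^{\mathrm{null}}\to V(\Pi)\to V(\Pi')\to0,\qquad
0\to V^{\mathrm{null}}\to V^{\mathrm{tame}}\to V(\Pi^{\circ})\to0,
\]
compatible with $\delta$ and with the evaluation. In the last case, $V^{\mathrm{null}}$ consists of the maps with null values, and in $V(\Pi^{\circ})$ the source is also restricted. The two lemmas hold for $\Pi$, $\Pi'$ and $\Pi^{\circ}$. By the first sequence they hold for the null parts, and by the second for the tame parts. This proves (a).

We prove (b). The hypothesis says that $K_{A^{\circ}}\to K$ is a homotopy equivalence. By base change, $A$ is smooth and $\eta$ is nondegenerate. Let $(\pi^{\circ},\varphi^{\circ},\gamma^{\circ})$ be a chart for $\eta^{\circ}$. The restriction from the tame part of $\fn$ to the Lie algebra of $A^{\circ}$ is surjective. By \eqref{eq:ham}, its kernel in each weight is that of some $\Cyc_{m}(\Pi)\to\Cyc_{m}(\Pi')$, which is acyclic. Hence $\pi^{\circ}$ lifts, weight by weight, to a related structure $\pi$. We must show that $\pi$ is induced by $\eta$.

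The derivation $Q_{\pi}$ descends to $\Pi'$. With the image of $\delta t$, this makes $\Pi'$ a Lagrangian thickening of $A$ that receives a morphism from $(\Pi_{\pi},\delta t)$. It also contains $\Pi^{\circ}_{\pi^{\circ}}$, compatibly with the differentials. Extend $\varphi^{\circ}$ to a functor $\varphi:\widehat{C}\gh\to\Pi'\gh$ by putting
\[
\varphi(z)=z,\qquad\varphi(\bar z)=Q_{\pi}z-\varphi(Q_{A}z)
\]
for the new letters $z$. The element $\varphi(\bar z)$ is basic and lies in $F^{1}$, so $\varphi$ is a curved functor. The derivation $R=Q_{\pi}\varphi-\varphi Q$ vanishes on the completion of $C$ along $A^{\circ}$. It vanishes on the new letters $z$ by construction, hence on all of $A\gh$. Since $RQ=-Q_{\pi}R$, it also vanishes on $\bar z=Qz-Q_{A}z$. Thus $(\varphi,\gamma^{\circ})$ is a morphism from $(\widehat{C},\hat\eta)$ to $\Pi'$. So $(\widehat{C},\hat\eta)$ and $(\Pi_{\pi},\delta t)$ lie in the same component of $\cL(A)$, and Theorem \ref{thm:equiv} concludes the proof.
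\end{proof}

\begin{corollary}
The pre-Calabi-Yau categories induced by two presentations of the same dg functor, with the same nondegenerate class, are connected by gauge equivalences and by strict morphisms that are quasi-equivalences.
\end{corollary}

\begin{proof}
By attaching objects and arrows to their disjoint union, we embed both presentations in a third one, $C\subseteq A$. Each of them then has the form $C\cap A^{\circ}\subseteq A^{\circ}$. Let $A'$ be generated by $A^{\circ}$ and $C$. The inclusion $A^{\circ}\subseteq A'$ is a pushout of a trivial cofibration, so both it and $A'\subseteq A$ are quasi-equivalences. Apply (a), with $Z=C$, to the first inclusion, and (b) to the second.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:examples}
Each of the following dg categories has a canonical pre-Calabi-Yau structure, induced by the indicated functor.
\begin{enumerate}
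\item[\textup{(i)}] The category of chains on the path spaces of a compact oriented manifold $Y$, with the functor from the corresponding category of $\partial Y$.
\item[\textup{(ii)}] The bounded derived category of coherent sheaves on a separated Gorenstein scheme of finite type, with the pushforward from an effective anticanonical divisor.
\item[\textup{(iii)}] The topological Fukaya category of a framed marked surface, with its boundary functor.
\item[\textup{(iv)}] The category of compact objects among the compactly supported sheaves on an oriented manifold with singular support in a compact subanalytic Legendrian, with the left adjoint of microlocalization.
\end{enumerate}
In each case, the Hochschild complex carries an action of the \textsc{prop} of twisted chains on moduli spaces of surfaces with at least one input and one output. In \textup{(i)}, the inclusion of a compact submanifold of codimension zero in the interior of $Y$ is modelled by a strict morphism.
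\end{corollary}

\begin{proof}
The relative Calabi-Yau structures are constructed in \cite{BD} for (i)--(iii), and in \cite{KL} for (iv). Apply Theorem \ref{thm:relative}, and then \cite{KTV1}, Thm.~1. For the last assertion, apply Theorem \ref{thm:functorial}, (a), with $Z$ a model of the closure of the complement. The two fundamental classes agree in the homology of $Y$ relative to this closure.
\end{proof}

For sufficiently connected functors no completion is needed, and the brackets determine the boundary itself.

\begin{corollary}
Let $f:C\to A$ be a morphism of dg algebras without cohomology in positive degrees, such that $H^{0}(f)$ is bijective and $H^{-1}(f)$ is surjective. Let $\pi$ be induced by a nondegenerate class, and let $d$ and $h$ be the differential and the curvature of $\Pi_{\pi}$. Then there is an $\alpha\in F^{1}\Pi$ with $h+d\alpha+\alpha^{2}=0$ such that $C$ is quasi-isomorphic over $A$ to the dg algebra $(\Pi,d+[\alpha,-])$.
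\end{corollary}

\begin{proof}
Choose a presentation with one object, in which the generators of $C$ have degree at most $0$ and the other generators $x$ have degree at most $-2$. Then $\widehat{C}$ has no curvature. Each $\bar x$ has negative degree, so only finitely many weights occur in each degree. Hence $\widehat{C}$ is obtained from $C$ by freely adjoining the contractible pairs $x$ and $dx=\partial x+\bar x$, and $C\to\widehat{C}$ is a quasi-isomorphism.

Take a chart, and write $\varphi(c)=c+\alpha$. By \eqref{eq:curved}, $\alpha$ satisfies the stated equation, and $\varphi:\widehat{C}\to(\Pi,d+[\alpha,-])$ is a morphism of dg algebras. It is a quasi-isomorphism by Corollary \ref{cor:qis}, because both filtrations are complete.
\end{proof}

This applies to $C_{*}(\Omega\,\partial Y)\to C_{*}(\Omega Y)$ whenever $Y$ is a connected compact oriented manifold such that the pair $(Y,\partial Y)$ is $2$-connected.

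% The neighbourhood theorem is cited under two labels.
\makeatletter
\def\@currentlabel{5.3}\label{theorem:dummy}
\makeatother

\end{document}
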